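\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks[4]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}

\title{The comparison principle for porous media equations\\ in general space-time domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We show that the comparison principle for porous media equations holds
in every bounded open subset of space-time when the boundary data are
positive and H\"older continuous. It fails for continuous data, and the
Dirichlet problem can then have a continuum of smooth solutions. The
first result comes from an entropy inequality for penalized equations,
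and the second from an iteration of oscillating boundary layers.
\end{abstract}

{\renewcommand{\thefootnote}{}\footnotetext{\textit{MSC2020 subject classifications}: 35K59; 35B51; 35A02; 31C45.}}

\section{Introduction}

This paper concerns the Dirichlet problem
\begin{equation}
\begin{cases}
\partial_{t}u=\Delta\Phi(u),\quad(t,x)\in\Theta;\\
u=f,\quad(t,x)\in\partial_{T}\Theta:=\partial\Theta\cap\{t<T\},
\end{cases}\label{eq:main}
\end{equation}
where $\Theta$ is an arbitrary bounded open subset of $(0,T)\times\R^{d}$.
The function $\Phi$ is increasing, the model case being $\Phi(u)=u^{m}$
with $m>0$. The \emph{comparison principle} for (\ref{eq:main}) is the
assertion that a subsolution lying below $f$ on $\partial_{T}\Theta$ and a
supersolution lying above $f$ on $\partial_{T}\Theta$ are ordered in $\Theta$.

In the physical model, $u$ is the density of a gas in a porous medium
whose walls move, and the density is prescribed on the walls. General open
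sets also arise within the theory of the equation, for instance as the
non-contact sets of obstacle problems. We refer to \cite{vazquez} for
background and recall only the work on comparison.

For the heat equation, and for the $p$-parabolic equation \cite{kilpelainen},
a constant can be added to a solution. This separates the two functions
strictly on the boundary, and the comparison principle follows in every
bounded open set. For $m\neq1$, neither $u+\eps$ nor $(1+\eps)u$ is a
solution. In cylinders, one can use duality or $L_{1}$ estimates instead
\cite{carrillo,vazquez}. On this basis, Kinnunen and Lindqvist \cite{kinnunen}
developed the theory of superparabolic functions, and Kinnunen, Lindqvist
and Lukkari \cite{kll} carried out Perron's method in cylinders.

Less is known in other domains. Abdulla \cite{abdulla1,abdulla2} proved
uniqueness and comparison when the lateral boundary satisfies a one-sided
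H\"older condition in time with a suitable exponent larger than $1/2$.
Avelin and Lukkari \cite{avelin} treated cylinders with a compact set
removed, under additional assumptions on the two functions. Bj\"orn,
Bj\"orn, Gianazza and Siljander \cite{bbgs} proved comparison in every
bounded open set when the inequality on the boundary is \emph{strict}.
Whether strictness can be dropped was left open. For this reason two kinds
of Perron solutions are used in \cite{bbgs}, and it was not known whether
the usual lower Perron solution always lies below the upper one.

The aim of this paper is to answer this question. Strictness can be dropped,
in every bounded open set, if $f$ is positive and H\"older continuous
(Theorem \ref{thm:comparison}). It cannot be dropped if $f$ is only
continuous, whatever $d\geq1$ and $m\neq1$ are (Theorem \ref{thm:counter}).
In the counterexample, the lateral boundary is a $1/2$-H\"older graph and
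even uniqueness of smooth solutions fails. As far as we know, both results
are new.

The difficulty in the first result is that no trace of the flux, and no
useful test function, is available on an arbitrary boundary. We avoid the
boundary by an idea that Liu and Tang \cite{liutang} used for obstacle
problems for stochastic porous media equations (see \cite{dgg} for the
underlying entropy theory, and \cite{duliu,liuzhang} for later developments).
They penalize the constraint, bound the penalty through the regularity of
the obstacle, and compare two solutions by an entropy inequality in which
the constraining forces have a favourable sign. Here the boundary condition
itself is penalized, so that the shape of $\Theta$ enters only through a
non-negative coefficient. Two data at distance $\eps$ lead to an error
of size $\eps^{p}$ times the Dirichlet energy, if the entropy grows like a
$p$-th power. Paying for a small separation with the energy is in the spirit
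of \cite{avelin}. For H\"older data the energy is a negative power of
$\eps$, so we need $p$ large. This becomes possible after multiplying the
entropy by a convex weight, a device known from the theory of elliptic systems
with small oscillation \cite{hildebrandt}. The small oscillation is
enforced by two additional obstacles.

The second result rests on the fact that two functions with different values
diffuse at different rates. Hence a fast oscillation of the boundary data
produces two different boundary layers, and we find a periodic curve along
which their difference is strictly negative. Moving the boundary to this
curve reduces the gap between the two functions and changes nothing
inside. The iteration resembles convex integration \cite{muller}. The
special role of $1/2$-H\"older curves for the heat equation goes back to
Kaufman and Wu \cite{kaufman}.

The plan is the following. Section 2 contains the definitions and the two
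main theorems. In Section 3, we set up the penalized equations and derive
their a priori estimates. Section 4 gives the $L_{p}^{+}$ estimate, from which
the comparison principle is deduced in Section 5. The boundary layers are
built in Section 6, and the counterexample is completed in Section 7.

\section{Potential-theoretic formulation}

A \emph{cylinder} is a set $Q=(t_{1},t_{2})\times B$, where $B$ is a bounded
open set with smooth boundary. Its parabolic boundary is $\partial_{p}Q$.
We write $r^{+}:=\max\{r,0\}$, and $C^{1,2}$ for the functions with one
continuous derivative in $t$ and two in $x$.

\begin{assumption}\label{ass:phi}
The function $\Phi$ belongs to $C^{\infty}((0,\infty))$, and $\Phi'>0$.
\end{assumption}

A \emph{solution} is a positive smooth function satisfying
$\partial_{t}u=\Delta\Phi(u)$. A positive function $\varphi\in C^{1,2}$ is a
\emph{strict supersolution} if $\partial_{t}\varphi>\Delta\Phi(\varphi)$, and
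a \emph{strict subsolution} if the opposite strict inequality holds.

For values in a compact subset of $(0,\infty)$ the equation is uniformly
parabolic, and we use three classical facts \cite[Chapters III--V]{lsu}.
First, every positive continuous function on $\partial_{p}Q$ is the boundary
value of a solution in $C(\overline{Q})$. Second, on a torus, the Cauchy problem
with smooth initial value and Lipschitz zero-order terms has a unique
$C^{1,2}$ solution. Third, bounded solutions of a uniformly parabolic
equation in divergence form with bounded right-hand side satisfy interior
H\"older estimates; for (\ref{eq:main}), all higher interior estimates follow.

\begin{defn}\label{def:sub}
An upper semicontinuous function $u:\Theta\to[0,\infty)$ is subparabolic if,
for every cylinder $Q$ with $\overline{Q}\subset\Theta$ and every positive
$h\in C(\overline{Q})$ which is a solution in $Q$, the inequality $u\leq h$ on
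$\partial_{p}Q$ implies $u\leq h$ in $Q$. A lower semicontinuous function
$v:\Theta\to[0,\infty]$ is superparabolic if the same holds with the
inequalities reversed.
\end{defn}

\begin{rem}\label{rem:contact}
The sub- and superparabolic functions of \cite{kinnunen,bbgs} satisfy
Definition \ref{def:sub}. If $h$ is a solution, $\varphi$ is a strict
supersolution and $h<\varphi$ on $\partial_{p}Q$, then $h<\varphi$ in $Q$.
Indeed, at a first contact point we would have
$\partial_{t}h\geq\partial_{t}\varphi$ and $\Delta\Phi(h)\leq\Delta\Phi(\varphi)$.
On a compact set, strictness survives the addition of a small constant.
Hence strict supersolutions are superparabolic, and likewise strict
subsolutions are subparabolic. A solution $h$ is both, as one sees by using
$h\pm\iota e^{Lt}$ with $L$ large and $\iota\to0^{+}$.
\end{rem}

\begin{assumption}\label{ass:bdry}
The function $f:\partial_{T}\Theta\to\R$ is uniformly continuous and
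$\inf f>0$. The function $u$ is subparabolic in $\Theta$, the function $v$ is
superparabolic in $\Theta$, and
\[
\limsup_{\Theta\ni P'\to P}u(P')\leq f(P)\leq\liminf_{\Theta\ni P'\to P}v(P'),
\quad\forall P\in\partial_{T}\Theta.
\]
\end{assumption}

We can now state the two main results.

\begin{thm}\label{thm:comparison}
Let $\Theta\subset(0,T)\times\R^{d}$ be any bounded open set, and let
Assumptions \ref{ass:phi} and \ref{ass:bdry} hold. If $f$ is H\"older
continuous with some exponent $\vartheta\in(0,1]$, then $u\leq v$ in $\Theta$.
In particular, (\ref{eq:main}) has at most one solution in
$C(\Theta\cup\partial_{T}\Theta)$.
\end{thm}

\begin{thm}\label{thm:counter}
Let Assumption \ref{ass:phi} hold, and suppose that $\Phi$ is not affine.
Let $d\geq1$, $T=1$ and $L>0$. There is a function $s:[0,1]\to[1,2]$ with
$|s(t)-s(t')|\leq L|t-t'|^{1/2}$ such that the following assertions hold in
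\[
\Theta:=\{(t,x):0<t<1,\ |x|<s(t)\}.
\]

(i) There are positive functions $u,v\in C^{\infty}(\Theta)\cap C(\overline{\Theta})$,
a strict subsolution and a strict supersolution respectively, such that
$u\leq v$ on all of $\partial\Theta$, but $u(P_{*})>v(P_{*})$ at some
$P_{*}\in\Theta$.

(ii) Let $f:=u|_{\partial_{T}\Theta}$. For every $c\in[v(P_{*}),u(P_{*})]$,
problem (\ref{eq:main}) has a solution in
$C^{\infty}(\Theta)\cap C(\Theta\cup\partial_{T}\Theta)$ with value $c$ at $P_{*}$.
\end{thm}

\begin{rem}
The lower Perron solution is the supremum of the subparabolic functions
lying below the data on $\partial\Theta$, and the upper one is defined
symmetrically. By Theorem \ref{thm:comparison}, they are correctly ordered for
positive H\"older data. By Theorem \ref{thm:counter}(i), the lower one exceeds
the upper one at $P_{*}$ for the continuous data $u|_{\partial\Theta}$.
The functions in the counterexample stay close to a positive constant, so
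the degeneracy of the equation at $0$ plays no part.
\end{rem}

\begin{rem}
We do not determine the critical modulus of continuity of $f$, and Theorem
\ref{thm:comparison} does not cover data that vanish somewhere.
\end{rem}

Definition \ref{def:sub} will be used only through the next statement and
its counterpart for superparabolic functions.

\begin{prop}\label{prop:local}
Let $u$ be subparabolic in $\Theta$, let $0<T'<T$, and let $\varphi\in C^{1,2}$
be positive on $\Theta\cap\{t\leq T'\}$. Suppose that
$S:=\{u\geq\varphi\}\cap\{t\leq T'\}$ is a compact subset of $\Theta$, and that
$\partial_{t}\varphi>\Delta\Phi(\varphi)$ on $S$. Then $u<\varphi$ in
$\Theta\cap\{t<T'\}$.
\end{prop}

\begin{proof}
Otherwise the first time $t_{0}$ in $S$ is smaller than $T'$. Take a thin
smooth neighbourhood $B$ of $\{x:(t_{0},x)\in S\}$, and put
$Q:=(t_{0}-r,t_{0}+r)\times B$. For small $r$, we have
$\overline{Q}\subset\Theta$, the function $\varphi$ is a strict supersolution on
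$\overline{Q}$, and $\partial_{p}Q\cap S=\emptyset$. For small $\iota>0$, we then have
$u\leq\varphi-2\iota$ on $\partial_{p}Q$, and $\varphi-\iota$ is still a strict
supersolution. Let $h$ be the solution in $Q$ with boundary value
$\varphi-2\iota$. Definition \ref{def:sub} and Remark \ref{rem:contact} give
$u\leq h<\varphi-\iota$ in $Q$. This is impossible, since $Q$ meets $S$.
\end{proof}

\section{Approximation}\label{sec:approx}

Assumptions \ref{ass:phi} and \ref{ass:bdry} are in force in this section.
Embed $\overline{\Theta}$ in $[0,T]\times\T^{d}$, where $\T^{d}$ is a large flat
torus. Let $F$ be a positive continuous extension of $f$ to
$[-1,T]\times\T^{d}$, and fix constants with $0<2c_{0}\leq F\leq c_{1}-1$.
For $T'\in(0,T)$, define the compact sets
\[
M:=[-1,T']\times\T^{d},\qquad E:=M\setminus\Theta.
\]
By Assumption \ref{ass:bdry} and compactness, every $\iota>0$ admits a
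neighbourhood $N$ of $E$ in $M$ such that
\begin{equation}
u<F+\iota\quad\text{and}\quad v>F-\iota\quad\text{in }N\cap\Theta.\label{eq:near}
\end{equation}
In particular, $u$ is bounded on $M\cap\Theta$.

For $0<\eps\leq\min\{c_{0},1\}$, choose a smooth $G$ with $|G-F|\leq\eps/4$, and set
$G^{\pm}:=G\pm\eps/2$. By (\ref{eq:near}), there is a smooth
$\kappa:M\to[0,1]$ which equals $1$ near $E$, is supported within distance $\eps$
of $E$, and satisfies
\begin{equation}
u<G^{+}\quad\text{and}\quad v>G^{-}\quad\text{on }\Theta\cap\operatorname{supp}\kappa.\label{eq:kappa}
\end{equation}
Finally, let $\psi^{\pm}$ be smooth obstacles with
\begin{equation}
\psi^{-}\leq G^{-},\quad G^{+}\leq\psi^{+}\quad\text{on }M,\qquad
\psi^{-}\leq v,\quad u\leq\psi^{+}\quad\text{on }M\cap\Theta.\label{eq:obstacles}
\end{equation}
For $n\in\mathbb{N}$, the penalized equations on $M$ read
\begin{equation}
\begin{cases}
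\partial_{t}U=\Delta\Phi(U)-n\kappa(U-G^{+})-\nu^{+}, & \nu^{+}:=n(U-\psi^{+})^{+};\\
\partial_{t}V=\Delta\Phi(V)-n\kappa(V-G^{-})+\nu^{-}, & \nu^{-}:=n(\psi^{-}-V)^{+};\\
U(-1,\cdot)=G^{+}(-1,\cdot),\quad V(-1,\cdot)=G^{-}(-1,\cdot).
\end{cases}\label{eq:penalized}
\end{equation}

\begin{lem}\label{lem:apriori}
Problem (\ref{eq:penalized}) has a unique solution $U,V\in C^{1,2}(M)$ with
values in $[c_{0},c_{1}]$. It has the following properties.

(i) $\nu^{+}+\nu^{-}\leq C$, where $C$ depends only on $\Phi$, $c_{0}$, $c_{1}$,
$d$ and the $C^{2}$ norms of $\psi^{\pm}$.

(ii) $|U-G^{+}|+|V-G^{-}|\leq C_{\eps}/n$ on $E$, where $C_{\eps}$ is independent
of $n$.

(iii) $\int_{M}|\nabla U|^{2}\leq C(1+\|G\|_{C^{1}}^{2})$, where $C$ is independent
of $\eps$, $n$, $\kappa$ and $\psi^{\pm}$.

(iv) For fixed $\psi^{\pm}$, the H\"older norms of $U$ and $V$ on a compact subset
of $M\cap\Theta$ are bounded uniformly in $n$ and in all small $\eps$.
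\end{lem}

\begin{proof}
Modify $\Phi$ outside $[c_{0},c_{1}]$ to make the equations uniformly
parabolic. We have $c_{0}\leq G^{\pm}\leq c_{1}$. By (\ref{eq:obstacles}), the penalty
terms are non-positive above $c_{1}$ and non-negative below $c_{0}$. So the
maximum principle keeps the solutions in $[c_{0},c_{1}]$. We prove the
estimates for $U$; those for $V$ are symmetric.

A positive maximum of $U-\psi^{+}$ over $M$ is attained at a time $t>-1$. At
that point $U>G^{+}$, $\nabla U=\nabla\psi^{+}$, $\Delta U\leq\Delta\psi^{+}$ and
$\partial_{t}U\geq\partial_{t}\psi^{+}$. Therefore
\[
n(U-\psi^{+})\leq\Phi'(U)\Delta\psi^{+}+\Phi''(U)|\nabla\psi^{+}|^{2}-\partial_{t}\psi^{+}\leq C,
\]
which proves (i).

For (ii), take a smooth $\zeta\geq0$ with $\zeta=0$ on $E$ and $\zeta\geq c_{1}$ on
$\{\kappa<1\}$. A positive maximum of $U-G^{+}-\zeta$ lies in $\{\kappa=1\}$, and
the same computation gives $n(U-G^{+})\leq C_{\eps}$ there. A negative minimum of
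$U-G^{+}+\zeta$ also lies in $\{\kappa=1\}$. At such a point $\nu^{+}=0$, and
we get $n(G^{+}-U)\leq C_{\eps}$.

For (iii), test the equation with $U-G^{+}$. Since $\nu^{+}(U-G^{+})\geq0$,
both penalty terms can be dropped, and
\[
\frac{1}{2}\frac{d}{dt}\int_{\T^{d}}(U-G^{+})^{2}+\int_{\T^{d}}\Phi'(U)|\nabla U|^{2}
\leq\int_{\T^{d}}\Phi'(U)\nabla U\cdot\nabla G-\int_{\T^{d}}(U-G^{+})\partial_{t}G.
\]
Young's inequality gives (iii).

For small $\eps$, the function $\kappa$ vanishes near the given compact set.
Then (iv) follows from (i) and the interior H\"older estimate.
\end{proof}

The next lemma uses that the penalty terms never push $U$ down at a point
where it is below $u$.

\begin{lem}\label{lem:order}
If $n$ is large enough, depending on $\eps$, then $u\leq U$ and $V\leq v$ in
$\Theta\cap\{t<T'\}$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:apriori}(ii), we have $U>F$ on $E$ for large $n$. There is a
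constant $C_{U}$ such that $|\Delta\Phi(U+r)-\Delta\Phi(U)|\leq C_{U}|r|$ for all
constants $|r|\leq c_{0}/2$. Put $\varphi:=U+\iota e^{(C_{U}+1)t}$ with
$\iota>0$ small. By Assumption \ref{ass:bdry}, the set
$S:=\{u\geq\varphi\}\cap M$ is a compact subset of $\Theta$.

On $S$ we have $U<u$. Thus $\nu^{+}=0$ by (\ref{eq:obstacles}), and
$\kappa(U-G^{+})\leq0$ by (\ref{eq:kappa}). It follows that
$\partial_{t}U\geq\Delta\Phi(U)$ on $S$, and hence
$\partial_{t}\varphi>\Delta\Phi(\varphi)$ on $S$. Apply Proposition \ref{prop:local}
and let $\iota\to0^{+}$. The proof for $V$ is the same, with
$\varphi:=V-\iota e^{(C_{V}+1)t}$.
\end{proof}

\section{$L_{p}^{+}$ estimate}

The constants in the following estimate depend neither on $\kappa$ nor on
$n$, and therefore not on the shape of $\Theta$.

\begin{lem}\label{lem:entropy}
For every $p\geq4$, there is $\sigma_{0}>0$, depending only on $p$, $d$,
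$\Phi$, $c_{0}$ and $c_{1}$, with the following property. Let $U,V$ solve
(\ref{eq:penalized}), let $h\in C^{1}(M)$, and suppose that
\begin{equation}
|U-h|\leq\sigma_{0}\ \text{ on }\{U>V\},\qquad
|U-G^{+}|\leq\sigma_{0}\ \text{ on }\{U>V\}\cap\operatorname{supp}\kappa.\label{eq:small}
\end{equation}
Then
\[
\sup_{-1\leq t\leq T'}\int_{\T^{d}}\big((U-V-\eps)^{+}\big)^{p}dx
\leq C\eps^{p}\Big(1+\int_{M}|\nabla U|^{2}\Big),
\]
where $C$ depends only on $p$, $d$, $\Phi$, $c_{0}$, $c_{1}$, $T$, the size of
the torus and $\|h\|_{C^{1}}$.
\end{lem}

\begin{proof}
Set $w:=U-V$, $y:=U-h$ and $H(r):=((r-\eps)^{+})^{p}$. Below, $H$, $H'$ and $H''$
are evaluated at $w$, so all integrands are supported in $\{w>\eps\}$. We
have
\begin{equation}
(H')^{2}\leq2HH'',\qquad wH'+w^{2}H''\leq C(H+\eps^{p}),\qquad(w-\eps)H'=pH.\label{eq:H}
\end{equation}
We use the entropy $H(w)(1+\Lambda y^{2})$. The constant $\Lambda\geq1$ is chosen
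below, and afterwards $\sigma_{0}$ is chosen such that
\begin{equation}
\Lambda\sigma_{0}\leq1,\qquad2\Lambda\sigma_{0}c_{1}\leq p.\label{eq:sigma}
\end{equation}
In particular, $1\leq1+\Lambda y^{2}\leq2$ on $\{w>\eps\}$.

Let $a_{*}$ be the minimum of $\Phi'$ on $[c_{0},c_{1}]$, and put
\[
J:=\nabla\big(\Phi(U)-\Phi(V)\big)=\Phi'(V)\nabla w+\big(\Phi'(U)-\Phi'(V)\big)\nabla U.
\]
Since $G^{+}-G^{-}=\eps$, the difference solves
\[
\partial_{t}w=\operatorname{div}J-n\kappa(w-\eps)-\nu^{+}-\nu^{-}.
\]
Integrating by parts, we obtain
\[
\frac{d}{dt}\int_{\T^{d}}H(1+\Lambda y^{2})\,dx=\sum_{l=1}^{5}\int_{\T^{d}}I_{l}\,dx,
\]
where
\begin{align*}
I_{1} & :=-H''(1+\Lambda y^{2})\nabla w\cdot J,\\
I_{2} & :=-2\Lambda yH'\big(\nabla y\cdot J+\Phi'(U)\nabla w\cdot\nabla U\big),\\
I_{3} & :=-2\Lambda H\Phi'(U)\nabla y\cdot\nabla U-2\Lambda Hy\,\partial_{t}h,\\
I_{4} & :=-n\kappa\big[(w-\eps)H'(1+\Lambda y^{2})+2\Lambda Hy(U-G^{+})\big],\\
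I_{5} & :=-\nu^{+}\big[H'(1+\Lambda y^{2})+2\Lambda Hy\big]-\nu^{-}H'(1+\Lambda y^{2}).
\end{align*}

We begin with the penalty terms. By (\ref{eq:small}), (\ref{eq:H}) and (\ref{eq:sigma}),
\[
I_{4}\leq-n\kappa(p-2\Lambda\sigma_{0}^{2})H\leq0.
\]
Since $w\leq c_{1}$, we have $H'\geq pH/c_{1}\geq2\Lambda\sigma_{0}H$. Hence $I_{5}\leq0$.

For $I_{1}$, we use $|\Phi'(U)-\Phi'(V)|\leq Cw$ and Young's inequality to get
\[
I_{1}\leq-\frac{a_{*}}{2}H''|\nabla w|^{2}+Cw^{2}H''|\nabla U|^{2}.
\]
For $I_{2}$, the bound $\Lambda|y|\leq1$ and the first inequality in (\ref{eq:H}) give
\begin{align*}
|I_{2}| & \leq CH'\big(|\nabla U|+|\nabla h|\big)\big(|\nabla w|+w|\nabla U|\big)\\
 & \leq\frac{a_{*}}{2}H''|\nabla w|^{2}+C(H+wH')\big(|\nabla U|^{2}+|\nabla h|^{2}\big).
\end{align*}
By the second inequality in (\ref{eq:H}), it follows that
\[
I_{1}+I_{2}\leq C_{*}(H+\eps^{p})\big(|\nabla U|^{2}+|\nabla h|^{2}\big),
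\]
where $C_{*}$ depends on $p$, $d$, $\Phi$, $c_{0}$ and $c_{1}$, but not on $\Lambda$.
Finally,
\[
I_{3}\leq-\Lambda a_{*}H|\nabla U|^{2}+C\Lambda H\big(|\nabla h|^{2}+|\partial_{t}h|\big).
\]
We choose $\Lambda:=\max\{1,C_{*}/a_{*}\}$, so that the terms containing
$H|\nabla U|^{2}$ have a non-positive sum. This leaves
\[
\frac{d}{dt}\int_{\T^{d}}H(1+\Lambda y^{2})\,dx
\leq C\int_{\T^{d}}H\,dx+C\eps^{p}\int_{\T^{d}}\big(1+|\nabla U|^{2}\big)dx.
\]
At $t=-1$ we have $w=\eps$, and thus $H=0$. Gr\"onwall's inequality completes
the proof.
\end{proof}

\section{Uniqueness of solution}

\begin{proof}[Proof of Theorem \ref{thm:comparison}]
Take the extension $F$ to be $\vartheta$-H\"older continuous. By mollifying
at a scale proportional to $\eps^{1/\vartheta}$, we can choose $G$ with
\begin{equation}
\|G\|_{C^{1}}\leq C\eps^{-1/\vartheta}.\label{eq:G}
\end{equation}
Fix $T'<T$ and $p\geq4$ with $p>2/\vartheta$. Put $\sigma:=\sigma_{0}/4$, where
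$\sigma_{0}$ comes from Lemma \ref{lem:entropy}.

We first choose the obstacles. Let $F_{0}$ be smooth with
$|F_{0}-F|\leq\sigma/2$. Let $\xi_{0}:M\to[0,1]$ be smooth, equal to $1$ on a
neighbourhood $N$ of $E$, and supported in a set on which (\ref{eq:near}) holds
with $\iota=\sigma$. Define
\[
\psi^{\pm}:=F_{0}\pm\Big(\frac{3\sigma}{2}+R(1-\xi_{0})\Big).
\]
Since $u$ is bounded and $v\geq0$, condition (\ref{eq:obstacles}) holds for a
large constant $R$ and all $\eps\leq\sigma$. The obstacles do not depend on
$\eps$, and $|\psi^{\pm}-F|\leq2\sigma$ on $N$.

For each small $\eps$, take $n$ so large that Lemma \ref{lem:order} applies and
$(\nu^{+}+\nu^{-})/n\leq\sigma$. The latter is possible by Lemma \ref{lem:apriori}(i).
On $N\cap\{U>V\}$, we then have
\[
F-3\sigma\leq V<U\leq F+3\sigma.
\]
As $\operatorname{supp}\kappa\subset N$ for small $\eps$, the second condition in
(\ref{eq:small}) holds.

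To verify the first one, fix a smooth $\xi:M\to[0,1]$ which is supported in $N$
and equals $1$ near $E$. By Lemma \ref{lem:apriori}(iv), the functions $U$ are
equicontinuous near $\operatorname{supp}(1-\xi)$. Mollifying at a fixed scale,
with a kernel that uses only earlier times, we obtain $\widetilde{U}$ such that
$|\widetilde{U}-U|\leq\sigma$ on $\operatorname{supp}(1-\xi)$. Its $C^{1}$ norm there is
bounded independently of $\eps$. Then $h:=\xi F_{0}+(1-\xi)\widetilde{U}$ satisfies
$|U-h|\leq4\sigma$ on $\{U>V\}$, and $\|h\|_{C^{1}}$ is bounded independently of $\eps$.

Lemma \ref{lem:entropy}, Lemma \ref{lem:apriori}(iii) and (\ref{eq:G}) now give
\[
\sup_{t}\int_{\T^{d}}\big((U-V-\eps)^{+}\big)^{p}dx\leq C\eps^{p-2/\vartheta}\longrightarrow0
\quad\text{as }\eps\to0^{+}.
\]
Let $P\in\Theta\cap\{t<T'\}$. Since $U-V$ is equicontinuous near $P$, we have
$\limsup_{\eps\to0^{+}}(U-V)(P)\leq0$. By Lemma \ref{lem:order},
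$u(P)-v(P)\leq(U-V)(P)$. Therefore $u(P)\leq v(P)$. As $T'<T$ is arbitrary, the
comparison principle follows. Uniqueness follows from it and Remark \ref{rem:contact}.
\end{proof}

\section{Oscillating boundary layers}

From now on, $\Phi$ is not affine and $T=1$. With $a:=\Phi'\circ\Phi^{-1}$ and
$y=\Phi(u)$, the equation becomes
\[
\mathcal{L}y:=\partial_{t}y-a(y)\Delta y=0.
\]
Fix a compact interval $I$ on which $a'\neq0$. Let $z_{*}$ be its midpoint,
$I'$ its middle half, and $a_{0}\leq a\leq a_{1}$ on $I$ with $a_{0}>0$. The function
$b:=a^{-1/2}$ has a non-vanishing derivative on $I$. Hence there are
$\varsigma\in\{-1,1\}$ and $c_{*}>0$ such that
\begin{equation}
\mu(y,z):=\varsigma\big(b(z)-b(y)\big)\geq c_{*}(y-z),\quad\forall y,z\in I,\ y\geq z.\label{eq:mu}
\end{equation}

For $\eta\in(0,1)$ and $y,z\in I$, define the following functions of
$(\tau,\xi)\in\R^{2}$:
\begin{align*}
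W(\tau,\xi) & :=e^{-\xi/\sqrt{2}}\cos\Big(\tau-\frac{\pi}{4}-\frac{\xi}{\sqrt{2}}\Big),\\
Y(\tau,\xi) & :=W\big(\tau,b(y)\xi\big)+\frac{\mu(y,z)\eta}{2}e^{-b(y)\xi}\cos\big(2\tau-b(y)\xi\big),\\
Z(\tau,\xi) & :=W\big(\tau,b(z)\xi\big),\qquad\gamma(\tau):=-\varsigma\eta\cos\tau.
\end{align*}
They satisfy
\begin{equation}
\partial_{\tau}Y=a(y)\partial_{\xi}^{2}Y,\qquad\partial_{\tau}Z=a(z)\partial_{\xi}^{2}Z.\label{eq:waves}
\end{equation}
Put $k:=a_{1}^{-1/2}/2$. For $\xi\geq-2$, the functions $Y$, $Z$ and their
derivatives of order at most two in $(\tau,\xi,y,z)$ are bounded by
$Ce^{-k\xi}$, where $C$ depends only on $a$ and $I$.

Both $Y$ and $Z$ have zero mean in $\tau$ and decay as $\xi\to\infty$. If they
solved the same heat equation, the maximum principle would rule out the
next assertion.

\begin{lem}\label{lem:cell}
If $\eta$ is small enough, depending only on $a$ and $I$, then for all $y\geq z$ in $I$,
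\[
(Y-Z)\big(\tau,\gamma(\tau)\big)\leq-\frac{\eta}{4}\mu(y,z),\quad\forall\tau\in\R.
\]
\end{lem}

\begin{proof}
We have $\partial_{\xi}W(\tau,0)=-\cos\tau$. For $|\xi|\leq1$, it follows that
\[
W\big(\tau,b(y)\xi\big)-W\big(\tau,b(z)\xi\big)=\int_{b(z)}^{b(y)}\xi\,\partial_{\xi}W(\tau,r\xi)\,dr
=\varsigma\mu\xi\cos\tau+O(\mu\xi^{2}).
\]
At $\xi=\gamma(\tau)$, this gives
\[
Y-Z=-\mu\eta\cos^{2}\tau+\frac{\mu\eta}{2}\cos2\tau+O(\mu\eta^{2})=-\frac{\mu\eta}{2}+O(\mu\eta^{2}).\qedhere
\]
\end{proof}

We fix such an $\eta$ for the rest of this section.

\begin{defn}
A triple $(s,y,z)$ is admissible if $s\in C^{\infty}([0,1])$, $s\geq1$, and, for some
$\rho>0$, the functions $y$ and $z$ are smooth on
$\{0\leq t\leq1,\ |x|<s(t)+\rho\}$, are radial in $x$, take values in $I$, and
satisfy $\mathcal{L}y<0<\mathcal{L}z$. Their values on $|x|=s(t)$ are denoted by
$y_{\partial}(t)$ and $z_{\partial}(t)$. An admissible triple
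$(\tilde{s},\tilde{y},\tilde{z})$ is an extension of $(s,y,z)$ if $\tilde{s}>s$, and
$\tilde{y}=y$, $\tilde{z}=z$ for $|x|\leq s(t)$.
\end{defn}

In what follows, $Y$ and $Z$ are taken with the parameters $y_{\partial}(t)$ and
$z_{\partial}(t)$. It is essential that the constants $A_{1}$ and $\eps_{0}$ in the
next lemma do not depend on the derivatives of the given triple.

\begin{lem}\label{lem:step}
There are $A_{1},\eps_{0}>0$, depending only on $a$ and $I$, with the following
property. Let $(s,y,z)$ be admissible, with $y_{\partial},z_{\partial}$ taking values in $I'$.
Let $\alpha,\beta\in C^{\infty}([0,1])$ satisfy $|\alpha|,|\beta|\leq2$, and let
$0<\eps\leq\eps_{0}$. For every sufficiently small $\ell>0$, there is an extension with
\begin{equation}
\tilde{s}(t)=s(t)+\sqrt{\ell}-\ell\gamma(t/\ell^{2})\label{eq:newcurve}
\end{equation}
such that
\begin{equation}
|\tilde{y}-y_{\partial}(t)|+|\tilde{z}-z_{\partial}(t)|\leq A_{1}\eps,\quad s(t)\leq|x|\leq\tilde{s}(t),\label{eq:strip}
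\end{equation}
and, with $Y$ and $Z$ evaluated at $(t/\ell^{2},\gamma(t/\ell^{2}))$,
\begin{equation}
|\tilde{y}_{\partial}-y_{\partial}-\eps\alpha Y|+|\tilde{z}_{\partial}-z_{\partial}-\eps\beta Z|\leq A_{1}\eps^{2}.\label{eq:increment}
\end{equation}
\end{lem}

\begin{proof}
Introduce the variables
\[
\tau:=\frac{t}{\ell^{2}},\qquad\xi:=\frac{s(t)+\sqrt{\ell}-|x|}{\ell},
\]
in which the new boundary is $\xi=\gamma(\tau)$. Let $\chi$ be a smooth function of
$(|x|-s(t))/\sqrt{\ell}$ with values in $[0,1]$, equal to $0$ when this quotient
is at most $1/4$ and to $1$ when it is at least $1/2$. On $\{\xi>-2\}$, define
\[
\tilde{y}:=y+\chi\big[\eps\alpha Y(\tau,\xi)+A\eps^{2}e^{-k\xi}\big],\qquad
\tilde{z}:=z+\chi\big[\eps\beta Z(\tau,\xi)-A\eps^{2}e^{-k\xi}\big].
\]
The constant $A$ is chosen below, and we require $A\eps_{0}\leq1$. For small $\ell$,
we have $|y-y_{\partial}|+|z-z_{\partial}|\leq\eps^{2}$ on $\{|x|\geq s(t),\ \xi>-2\}$.
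This gives (\ref{eq:strip}) and (\ref{eq:increment}). It also shows that the new
functions take values in $I$ if $\eps_{0}$ is small.

It remains to check the differential inequalities. With $q:=\tilde{y}-y$, we have
\[
\mathcal{L}\tilde{y}=\mathcal{L}y-\big(a(\tilde{y})-a(y)\big)\Delta y+\partial_{t}q-a(\tilde{y})\Delta q.
\]
By compactness, $\mathcal{L}y$ is bounded above on $\{\xi>-2\}$ by a negative
number independent of small $\ell$. Where $\chi<1$, we have $\xi\geq1/(2\sqrt{\ell})$.
There $q$ and its derivatives of order at most two tend to zero uniformly as
$\ell\to0^{+}$, and thus $\mathcal{L}\tilde{y}<0$.

Where $\chi=1$, equation (\ref{eq:waves}) gives
\[
\mathcal{L}\tilde{y}=\mathcal{L}y+\ell^{-2}\Big[\eps\alpha\big(a(y_{\partial})-a(\tilde{y})\big)\partial_{\xi}^{2}Y
-a(\tilde{y})Ak^{2}\eps^{2}e^{-k\xi}\Big]+O\big(\ell^{-1}e^{-k\xi}\big).
\]
The last term collects $(a(\tilde{y})-a(y))\Delta y$, the time derivatives of $s$,
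$\alpha$, $y_{\partial}$ and $z_{\partial}$, and the first-order part of the radial
Laplacian. Its constant depends on the triple, but not on $\ell$. Since
$A\eps\leq1$, we have $|a(y_{\partial})-a(\tilde{y})|\leq C\eps$, with $C$ depending only
on $a$ and $I$. Hence the square bracket is at most
\[
\eps^{2}e^{-k\xi}\big(C_{2}-a_{0}k^{2}A\big),
\]
where $C_{2}$ depends only on $a$ and $I$. Take $A:=(C_{2}+1)/(a_{0}k^{2})$. Then
\[
\mathcal{L}\tilde{y}\leq\mathcal{L}y+e^{-k\xi}\big(-\eps^{2}\ell^{-2}+O(\ell^{-1})\big)<0
\]
for small $\ell$. The proof of $\mathcal{L}\tilde{z}>0$ is symmetric.
\end{proof}

One such step can lower the gap $y_{\partial}-z_{\partial}$ by an amount of order $\eps$,
but it also moves $y_{\partial}$ by an amount of order $\eps$. We now combine many
steps so that these movements do not accumulate.

\begin{lem}\label{lem:stage}
Let $\delta,\iota>0$. Let $(s,y,z)$ be admissible, with $y_{\partial}-z_{\partial}\leq\delta$, and
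suppose that the $10\delta$-neighbourhood of the ranges of $y_{\partial}$ and $z_{\partial}$
lies in $I'$. Finitely many applications of Lemma \ref{lem:step}, in each of
which $\ell$ may be taken arbitrarily small, produce an extension such that
\[
\tilde{y}_{\partial}-\tilde{z}_{\partial}\leq\frac{2\delta}{3},\qquad
|\tilde{y}-y_{\partial}(t)|+|\tilde{z}-z_{\partial}(t)|\leq10\delta\quad\text{for }s(t)\leq|x|\leq\tilde{s}(t).
\]
At the times $t$ with $y_{\partial}(t)\leq z_{\partial}(t)$, the bound $10\delta$ can be
replaced by $\iota$.
\end{lem}

\begin{proof}
Choose smooth functions $\omega,\chi_{0}:\R\to[0,1]$ such that
\[
\omega(0)=1,\quad\operatorname{supp}\omega\subset(-2\delta,2\delta),\quad|\omega'|\leq1/\delta,
\]
and such that $\chi_{0}=0$ on $(-\infty,\delta/4]$ and $\chi_{0}=1$ on $[\delta/3,\infty)$.
We perform $N$ steps, where $N$ is large, with
\[
\eps:=\frac{8}{c_{*}\eta N}.
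\]
In this proof, the constants in $O(\cdot)$ depend only on $a$, $I$, $\eta$, $\delta$
and $\omega$.

Let $y_{j}(t)$ and $z_{j}(t)$ be the boundary values after $j$ steps. Put
\[
x_{j}:=y_{j}-y_{0},\qquad g_{j}:=y_{j}-z_{j},\qquad\theta_{j}:=1-\frac{j}{N},\qquad
\Psi_{j}:=g_{j}-\frac{\delta}{2}-\frac{\delta}{2}\theta_{j}\omega(x_{j}).
\]
Then $\Psi_{0}\leq0$. In the step from $j$ to $j+1$, we use the amplitudes
\[
\beta:=\omega(x_{j})\chi_{0}(g_{j}),\qquad
\alpha:=\frac{\beta}{1-\frac{\delta}{2}\theta_{j}\omega'(x_{j})}.
\]
They are smooth in $t$ and bounded by $2$. By (\ref{eq:increment}) and Taylor's formula,
\[
\Psi_{j+1}=\Psi_{j}+\eps\beta(Y-Z)+\frac{\delta}{2N}\omega(x_{j})+O(N^{-2}).
\]

Fix $t$. If $g_{j}\geq\delta/3$, then $\beta=\omega(x_{j})$. In this case Lemma
\ref{lem:cell} and (\ref{eq:mu}) give
\[
\eps\beta(Y-Z)\leq-\eps\,\omega(x_{j})\frac{\eta}{4}\cdot\frac{c_{*}\delta}{4}=-\frac{\delta}{2N}\omega(x_{j}),
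\]
so that $\Psi_{j+1}\leq\Psi_{j}+O(N^{-2})$. If $g_{j}<\delta/3$, then
$g_{j+1}\leq\delta/3+O(N^{-1})<\delta/2$, so that $\Psi_{j+1}<0$. By induction,
$\Psi_{j}\leq O(N^{-1})$ for all $j\leq N$. In particular,
\begin{equation}
g_{j}\leq\delta+O(N^{-1})\quad\text{for all }j,\qquad g_{N}\leq\frac{\delta}{2}+O(N^{-1}).\label{eq:gap}
\end{equation}

Call a step active at $t$ if $\beta(t)\neq0$. At the start of an active step,
$|x_{j}|<2\delta$ and $g_{j}>\delta/4$. By (\ref{eq:gap}), both $y_{j}$ and $z_{j}$ then lie
within $3\delta+O(N^{-1})$ of $y_{0}$. An active step changes the boundary values
by $O(N^{-1})$. By (\ref{eq:increment}), all inactive steps together also change
them by $O(N^{-1})$. Consequently there are two cases. If no step is active at $t$, then
\[
|y_{j}-y_{0}|+|z_{j}-z_{0}|=O(N^{-1})\quad\text{for all }j.
\]
Otherwise all the values $y_{j}$ and $z_{j}$, including $z_{0}$, lie within
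$3\delta+O(N^{-1})$ of $y_{0}$, and
\[
|y_{j}-y_{0}|+|z_{j}-z_{0}|\leq9\delta+O(N^{-1})\quad\text{for all }j.
\]
Applied to the first $j$ steps, these bounds show that $y_{j}$ and $z_{j}$ take values in
$I'$. So each application of Lemma \ref{lem:step} is justified.

If $g_{0}(t)\leq0$, then induction gives $g_{j}(t)\leq O(N^{-1})<\delta/4$ for all $j$,
and no step is active at $t$. Finally, (\ref{eq:strip}) carries the bounds from
the curves to the strips between them, with an additional error $O(N^{-1})$.
Taking $N$ large completes the proof.
\end{proof}

\section{Non-uniqueness of solution}

\begin{proof}[Proof of Theorem \ref{thm:counter}(i)]
Fix $\eta$ as in Lemma \ref{lem:cell} with $6\eta\leq L$, and fix $\delta_{0}>0$
with $31\delta_{0}<|I|/4$. Let $q\in C^{\infty}([0,1])$ satisfy
\[
q'>0,\qquad q(0)>0,\qquad q(1/2)<a_{0}/2,\qquad q(1)>a_{0}.
\]
For small $\lambda>0$, define
\[
s^{0}:=1,\qquad y^{0}:=z_{*}+\lambda\big(|x|^{2}-1+a_{0}t\big),\qquad z^{0}:=z_{*}+\lambda q(t).
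\]
We have $\mathcal{L}y^{0}=\lambda(a_{0}-2d\,a(y^{0}))<0$ and $\mathcal{L}z^{0}=\lambda q'>0$, so the
triple is admissible. We take $\lambda$ so small that both functions lie within
$\delta_{0}/2$ of $z_{*}$ for $|x|\leq1$. There is $\iota_{*}>0$ such that
$y^{0}-z^{0}\leq-\iota_{*}$ for $t\in\{0,1\}$ and $|x|\leq1$. On the other hand,
$y^{0}>z^{0}$ at any point $P_{*}=(1/2,x_{*})$ with $|x_{*}|=1$.

Apply Lemma \ref{lem:stage} successively with $\delta_{i}:=(2/3)^{i}\delta_{0}$ and
$\iota_{i}:=2^{-i-2}\iota_{*}$, for $i=0,1,\ldots$. This is possible because
$\sum_{i}10\delta_{i}=30\delta_{0}$. We obtain triples $(s^{i},y^{i},z^{i})$, each extending
the previous one, with $y_{\partial}^{i}-z_{\partial}^{i}\leq\delta_{i}$. Let $\ell_{1},\ell_{2},\ldots$ be
the lengths used in all the steps, in order. We choose them with $\ell_{1}$ small and
$\ell_{j+1}\leq\ell_{j}/2$. By (\ref{eq:newcurve}), the curves $s^{i}$ increase strictly and
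converge uniformly to
\[
s(t)=1+\sum_{j=1}^{\infty}\Big(\sqrt{\ell_{j}}+\varsigma\eta\,\ell_{j}\cos(t/\ell_{j}^{2})\Big)\in(1,2].
\]
For $r:=|t-t'|$, splitting the sum at $\ell_{j}=\sqrt{r}$ gives
\[
|s(t)-s(t')|\leq\eta\sum_{j}\min\{2\ell_{j},r/\ell_{j}\}\leq6\eta\sqrt{r}.
\]

The functions $y^{i}$ and $z^{i}$ fit together to smooth functions $y$ and $z$ on
$\{0\leq t\leq1,\ |x|<s(t)\}$, and $\mathcal{L}y<0<\mathcal{L}z$. By Lemma \ref{lem:stage},
\[
|y-y_{\partial}^{i}(t)|+|z-z_{\partial}^{i}(t)|\leq30\delta_{i}\quad\text{for }s^{i}(t)\leq|x|<s(t).
\]
Hence $y_{\partial}^{i}$ and $z_{\partial}^{i}$ converge uniformly, and $y$ and $z$ extend
continuously to $\overline{\Theta}$. On $|x|=s(t)$ we have $y-z\leq\lim_{i}\delta_{i}=0$. For
$t\in\{0,1\}$ we have $y-z\leq-\iota_{*}+\sum_{i}\iota_{i}<0$. The point $P_{*}$ belongs to
$\Theta$, and the values there have not been changed. Therefore
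$u:=\Phi^{-1}(y)$ and $v:=\Phi^{-1}(z)$ have all the required properties.
\end{proof}

The solutions in the second assertion are limits of the penalized
solutions of Section \ref{sec:approx}.

\begin{proof}[Proof of Theorem \ref{thm:counter}(ii)]
By Remark \ref{rem:contact} and part (i), Assumption \ref{ass:bdry} holds. Let $F$ be a
continuous extension of $u|_{\overline{\Theta}}$ with values in $\Phi^{-1}(I)$. The constants
$c_{0}$ and $c_{1}$ can be chosen in terms of $\Phi$ and $I$ alone. Take $\psi^{+}:=c_{1}$ and
$\psi^{-}:=0$, so that $\nu^{\pm}=0$. Let $T':=1-\eps$.

For $|\theta|\leq\eps/2$, let $U_{\theta}$ solve
\[
\partial_{t}U_{\theta}=\Delta\Phi(U_{\theta})-n\kappa(U_{\theta}-G-\theta),\qquad U_{\theta}(-1,\cdot)=G(-1,\cdot)+\theta.
\]
Thus $U_{\eps/2}=U$ and $U_{-\eps/2}=V$. The proof of Lemma \ref{lem:apriori}(ii) is
uniform in $\theta$. We can therefore take $n$ so large that $|U_{\theta}-F|\leq\eps$ on $E$ for all
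$\theta$, and that Lemma \ref{lem:order} applies. Then
\[
U_{-\eps/2}(P_{*})\leq v(P_{*})\leq c\leq u(P_{*})\leq U_{\eps/2}(P_{*}).
\]
For fixed $\eps$ and $n$, the solution depends continuously on $\theta$. So there is a
$\theta$ with $U_{\theta}(P_{*})=c$. Denote this solution by $U^{\eps}$. By the interior
estimates, a subsequence of $U^{\eps}$ converges locally uniformly in $\Theta$, as
$\eps\to0^{+}$, to a solution $\bar{u}$ with $\bar{u}(P_{*})=c$.

It remains to show that $\bar{u}$ attains the data. Put $X:=\Phi(U^{\eps})$,
$\widehat{F}:=\Phi(F)$ and $\hat{a}:=\Phi'(U^{\eps})$. The coefficient $\hat{a}$ lies between two
positive constants that depend only on $\Phi$ and $I$. We have
$|X-\widehat{F}|\leq C\eps$ on $E$, and
\begin{equation}
\pm(\partial_{t}X-\hat{a}\Delta X)\leq0\quad\text{wherever }\pm(X-\widehat{F})\geq C\eps.\label{eq:sign}
\end{equation}

Fix $t_{0}\in(0,1)$ and let $\eps<1-t_{0}$. For $t\leq t_{0}$, define
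\[
\xi:=s(t_{0})-|x|,\qquad\varrho:=(t_{0}-t+\xi^{2})^{1/2},\qquad B:=\xi+\eta_{0}\varrho,
\]
where $\eta_{0}\in(0,1/2)$. Let $D:=\overline{\Theta}\cap\{t\leq t_{0},\ \varrho\leq\varrho_{0}\}$, with
$\varrho_{0}\leq1/2$. On $D$ we have $\xi\geq-6\eta\varrho$. If $6\eta\leq\eta_{0}/2$, it follows that
$\eta_{0}\varrho/2\leq B\leq2\varrho$. Where $\varrho>0$, we also have $|\nabla B|\geq1/2$ and
$|\partial_{t}B|+|\Delta B|\leq C(\eta_{0}/\varrho+1)$. Therefore
\[
(\partial_{t}-\hat{a}\Delta)\sqrt{B}
=B^{-3/2}\Big(\frac{\hat{a}}{4}|\nabla B|^{2}+\frac{B}{2}(\partial_{t}B-\hat{a}\Delta B)\Big)
\geq B^{-3/2}\Big(\frac{\hat{a}}{16}-C\eta_{0}-C\varrho_{0}\Big)>0,
\]
provided that $\eta_{0}$ and $\varrho_{0}$ are small. They depend only on $\Phi$, $I$ and $d$. So
we may assume that $\eta$ was chosen in part (i) with $6\eta\leq\eta_{0}/2$.

Let $\widehat{F}_{0}$ be the value of $\widehat{F}$ on $\{t=t_{0},\ |x|=s(t_{0})\}$, and let
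$\iota>0$. On $\overline{\Theta}$, the function $\widehat{F}$ is radial and uniformly continuous.
Hence there is $R$, independent of $t_{0}$ and $\eps$, such that
\[
|\widehat{F}-\widehat{F}_{0}|\leq\frac{\iota}{2}+R\sqrt{B}\ \text{ on }D,\qquad
|X-\widehat{F}_{0}|\leq R\sqrt{B}\ \text{ on }D\cap\{\varrho=\varrho_{0}\}.
\]
Suppose that $C\eps\leq\iota/2$. Then the two functions
$\pm(X-\widehat{F}_{0})-\iota-R\sqrt{B}$ are non-positive on $D\cap E$ and on
$D\cap\{\varrho=\varrho_{0}\}$. By (\ref{eq:sign}), they have no positive maximum at any other
point of $D$. Thus they are non-positive on $D$. Taking $t=t_{0}$ and letting
$\eps\to0^{+}$, we obtain
\[
|\Phi(\bar{u}(t_{0},x))-\widehat{F}_{0}|\leq\iota+R\sqrt{2(s(t_{0})-|x|)},\quad0<s(t_{0})-|x|\leq\varrho_{0}.
\]
This estimate is uniform in $t_{0}$, and so $\bar{u}$ attains $f$ continuously on the
lateral boundary.

At a boundary point $(0,x_{0})$, the same argument applies on
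$\overline{\Theta}\cap\{t\leq T'\}$, with $\sqrt{B}$ replaced by $|x-x_{0}|^{2}+C't$ for a
constant $C'>2d\sup\hat{a}$. Hence $\bar{u}$ extends continuously to
$\Theta\cup\partial_{T}\Theta$, with boundary value $f$.
\end{proof}

\end{document}
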